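\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\D}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title{A large deviation principle for the eigenvalues of non-normal random matrices: Application to the single ring theorem and to convex matrix models}
\author{Claude}
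\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We prove a large deviation principle at speed $n^2$ for the empirical eigenvalue measure of three classes of non-normal complex random matrices. These are the bi-unitarily invariant matrices with prescribed singular values, the Feinberg--Zee model with any confining polynomial potential, and the matrix models defined by a uniformly convex noncommutative polynomial in $X$ and $X^*$. In each case the rate function has a single zero, the Brown measure of the limit. The eigenvalues are treated as a Coulomb gas with a many-body confinement, and the lower bounds come from the Gibbs variational formula. No estimate on the least singular value is used.

\medskip
\noindent\textit{MSC:} 60F10; 60B20; 46L54

\noindent\textit{Keywords:} Large deviation principle; Single ring theorem; Brown measure; Matrix model; Spherical integral; Relative entropy

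\section{Introduction}

This article starts from the Laplace principle of Garc\'ia-Zelada \cite{GZe} for Gibbs measures whose energy may be singular and need not be a sum over pairs. In that work, following Dupuis and Ellis \cite{DE}, the logarithm of an integral is written as an infimum of energy plus entropy. One inequality then follows from lower semicontinuity. The other follows by testing with a product measure, so that no well-separated configuration has to be built. We carry this method to a question that \cite{GZe} does not consider, the large deviations of the spectrum of non-normal, non-Gaussian invariant ensembles.

The large deviation principles that we know for the global spectrum of non-Hermitian matrices concern eigenvalues that form a two-body Coulomb gas. This covers the Ginibre and elliptic ensembles \cite{BZ,HP}, truncated unitary matrices \cite{PR} and normal matrix models \cite{CGZ}. For a general potential the eigenvalues are coupled to the off-diagonal part of the Schur form, and the two-body structure is lost.

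The standard example is the density $e^{-n\Tr v(X^*X)}$ of Feinberg and Zee \cite{FZ}, who predicted that the eigenvalues fill a disc or an annulus. The limit law was computed by Haagerup and Larsen \cite{HL}. Convergence to it, also for prescribed singular values, is the single ring theorem of Guionnet, Krishnapur and Zeitouni \cite{GKZ}, which was completed in \cite{RV} and localized in \cite{BES}. These proofs rely on bounds for the least singular value. Such bounds fail with probability much larger than $e^{-n^2}$, so they do not reach large deviations.

To our knowledge, the large deviation principle for the single ring theorem has remained open. We prove it for prescribed singular values and for the Feinberg--Zee model, with rate functions expressed through spherical integrals. We also prove it for all uniformly convex polynomial potentials, where no exact formula for the eigenvalue density is available. We do not treat real matrices, nor potentials that are neither convex nor bi-invariant.

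Several ingredients are due to others. The eigenvalue law of a bi-invariant matrix was found, in another form, by Kieburg and K\"osters \cite{KK}. The asymptotics of spherical integrals are those of Guionnet and Zeitouni \cite{GZ}. The large deviations of the diagonal of a randomly rotated bounded Hermitian matrix were obtained by Belinschi, Guionnet and Huang \cite{BGH}. We need unbounded spectra and use log-concavity instead, a tool that also appears in \cite{NaSh}. Our use of Langevin dynamics follows Guionnet and Shlyakhtenko \cite{GS}. The study of Brown measures through Gaussian triangular models goes back to Dykema and Haagerup \cite{DH} and \'Sniady \cite{Sn}.

The rest of this section gives the definitions and the results. Section \ref{s:law} describes the law of the eigenvalues. Section \ref{s:proof} explains the method and proves the general theorem. Section \ref{s:app} treats the three matrix models, and Section \ref{s:min} identifies the zeros of their rate functions.

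\subsection{Model}

On $M_n=M_n(\C)$ we write $\tr=\frac1n\Tr$ and $\|X\|_p=(\tr|X|^p)^{1/p}$, and $\|X\|$ is the operator norm. A vector $z\in\C^n$ is identified with $Z=\diag(z)$, so its $p$-norms are normalized as well. We put
\[
i_n(z)=\frac1n\sum_i\delta_{z_i},\qquad \Delta(z)=\prod_{i<j}(z_i-z_j),\qquad \Sigma(\mu)=\iint\log|z-w|\,d\mu(z)d\mu(w).
\]
The space $\cP(\C)$ of probability measures has the weak topology, and $\cP_c$ is the subset of compactly supported measures. Every large deviation principle (LDP) below holds in $\cP(\C)$, at speed $n^2$, with a rate function that has compact level sets.

Given symmetric continuous functions $\Phi_n:\C^n\to\R$, define the \textbf{Gibbs measures}
\begin{equation}\label{e:gibbs}
d\gamma_n=|\Delta(z)|^2e^{-n^2\Phi_n(z)}\,dz .
\end{equation}
We make the following assumptions, with constants $c,C>0$ independent of $n$.

\medskip\noindent\textbf{Stability (S).} $\Phi_n(z)\ge c\|z\|_2^2-C$.

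\smallskip\noindent\textbf{Limit assumption (A1).} There is $\Phi:\cP_c\to\R$ such that $\Phi_n(z^n)\to\Phi(\nu)$ whenever $\sup_n\|z^n\|_\infty<\infty$ and $i_n(z^n)\to\nu$.

\smallskip\noindent\textbf{Truncation assumption (A2).} For all $L,\eps>0$ there is $R$ such that the following holds for large $n$. If $\Phi_n(z)\le L$, one can change at most $\eps n$ coordinates of $z$ to get $w$ with $\|w\|_\infty\le R$ and $\Phi_n(w)\le\Phi_n(z)+\eps$.

\smallskip\noindent\textbf{Smoothing assumption (A3).} For $t\in[0,1]$ and $\|w\|_\infty\le1$,
\[
\Phi_n((1-t)z+tw)\le\Phi_n(z)+Ct(1+|\Phi_n(z)|).
\]
We denote by $\bar\Phi(\mu)=\liminf_{\cP_c\ni\nu\to\mu}\Phi(\nu)$ the lower semicontinuous envelope of $\Phi$.

\medskip
Let $V$ be a self-adjoint noncommutative polynomial in $X,X^*$, and let $\Prob^V_n$ be the probability measure on $M_n$ with density proportional to $e^{-n^2\tr V(X)}$. On any coordinate subspace of $M_n$, let $\db X$ be the Lebesgue measure normalized by $\int e^{-n^2\|X\|_2^2}\db X=1$. With $\mathcal T_n$ the space of strictly upper triangular matrices, the \textbf{triangular free energy} is
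\[
\Phi^V_n(z)=-\frac1{n^2}\log\int_{\mathcal T_n}e^{-n^2\tr V(Z+T)}\,\db T .
\]
We write $\nu_z$ for the probability measure on $\mathcal T_n$ with density proportional to this integrand.

For $\ell\in\R^n$ let $\D_\ell$ be the law of the diagonal of $U\diag(\ell)U^*$, where $U$ is Haar unitary. Let $\cY_m$ be the space of real functions on $(0,1]$ that are constant on each interval $(\frac{a-1}m,\frac am]$, and let $\cY=\bigcup_m\cY_m$. For $y\in\cY$ put
\[
\Lambda_n(y,\ell)=\frac1{n^2}\log\int\exp\Big(n\sum_iy(i/n)x_i\Big)\D_\ell(dx).
\]
By \cite[Theorem 1.1]{GZ}, if $\ell^n$ is uniformly bounded and $i_n(\ell^n)\to\sigma$, then $\Lambda_n(y,\ell^n)$ tends to a limit $\Lambda(y,\sigma)$. The function $\Lambda_n$ is symmetric in $\ell$, and
\begin{equation}\label{e:lip}
|\Lambda_n(y,\ell)-\Lambda_n(y,\ell')|\le\|y\|_\infty\|\ell-\ell'\|_1 .
\end{equation}
So the limit exists whenever $i_n(\ell^n)\to\sigma$ in the Wasserstein distance $W_1$, and it is $\|y\|_\infty$-Lipschitz in $\sigma$.

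For $\mu\in\cP(\C)$ let $q_\mu$ be the nonincreasing function on $(0,1)$ whose law is that of $\log|z|^2$ under $\mu$. When it is integrable, we set $\langle y,q\rangle=\int_0^1yq$ and
\[
J_\sigma(\mu)=\sup_{y\in\cY}\{\langle y,q_\mu\rangle-\Lambda(y,\sigma)\},\qquad
J^+_\sigma(\mu)=\sup_{y\in\cY,\ y\ge0}\{\langle y,q_\mu\rangle-\Lambda(y,\sigma)\}.
\]
Finally, for $\sigma\in\cP(\R)$ and $t\in(0,1)$ define
\[
r_\sigma(t)=\log\frac t{(1-t)u},\qquad\text{where $u>0$ solves }\int\frac{ue^s}{1+ue^s}\,d\sigma(s)=t .
\]
Equivalently $r_\sigma(t)=-\log\mathcal S(-t)$, where $\mathcal S$ is the $S$-transform of the law of $e^s$. The \textbf{single ring law} $\mu_\sigma$ is the rotation invariant measure with $q_{\mu_\sigma}=r_\sigma$. It is the Brown measure of the corresponding $R$-diagonal element \cite{HL,HS}.

\subsection{Main results}

\begin{theorem}[Coulomb gas with a many-body confinement]\label{t:gen}
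Assume (S) and (A1)--(A3). Let $F=\bar\Phi-\Sigma$, with $F=\infty$ where $\bar\Phi=\infty$. Then $n^{-2}\log\gamma_n(\C^n)\to-\inf F$. Under $\gamma_n/\gamma_n(\C^n)$, the measure $i_n$ satisfies the LDP with rate function $F-\inf F$.
\end{theorem}

\begin{theorem}[Prescribed singular values]\label{t:ring}
Let $\ell^n\in\R^n$ satisfy $i_n(\ell^n)\to\sigma$ in $W_1$. Let $X_n=U\diag(e^{\ell^n/2})U'$, where $U,U'$ are independent Haar unitaries. The empirical eigenvalue measure of $X_n$ satisfies the LDP with rate function
\[
I_\sigma(\mu)=J_\sigma(\mu)-\Sigma(\mu)+\frac12\iint\log\frac{e^s-e^t}{s-t}\,d\sigma(s)d\sigma(t)
\]
if $q_\mu\in L^1$, and $I_\sigma(\mu)=\infty$ otherwise. The only zero of $I_\sigma$ is $\mu_\sigma$.
\end{theorem}

The singular values need not be bounded, and $\sigma$ may have atoms.

\begin{theorem}[Feinberg--Zee model]\label{t:fz}
Let $V=v(X^*X)$, where $v$ is a nonconstant real polynomial with positive leading coefficient. Then $\Phi_n^V$ satisfies (S) and (A1)--(A3). Under $\Prob_n^V$ the empirical eigenvalue measure satisfies the LDP with rate function $F-\inf F$. If $\nu\in\cP_c$ is supported in $\C\setminus\{0\}$, then
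\begin{equation}\label{e:fz}
\Phi(\nu)=\inf_\sigma\{\mathcal E(\sigma)+J^+_\sigma(\nu)\}-\frac34,
\end{equation}
where the infimum is over $\sigma\in\cP(\R)$ with $\int(|s|+e^s)d\sigma<\infty$, and
\[
\mathcal E(\sigma)=\int v(e^s)\,d\sigma(s)-\frac12\iint\log\big(|e^s-e^t|\,|s-t|\big)\,d\sigma(s)d\sigma(t).
\]
The only zero of the rate function is $\mu_{\sigma_v}$, where $\sigma_v$ is the limiting spectral measure of $\log X^*X$.
\end{theorem}

\begin{theorem}[Convex potentials]\label{t:cvx}
Suppose that for some $c>0$ and all $n$ the function $X\mapsto\tr V(X)-c\|X\|_2^2$ is convex on $M_n$. Then $\Phi_n^V$ satisfies (S) and (A1)--(A3). Under $\Prob_n^V$ the empirical eigenvalue measure satisfies the LDP with rate function $F-\inf F$. Moreover, $X$ converges in $*$-moments to a bounded operator, and the Brown measure of this operator is the only zero of the rate function.
\end{theorem}

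Theorem \ref{t:cvx} applies, for instance, to $H_1+iH_2$, where $H_1,H_2$ are independent Hermitian matrices with uniformly convex polynomial potentials. In all three models, the empirical eigenvalue measure therefore leaves a given neighbourhood of its limit with probability at most $e^{-c'n^2}$, for some $c'>0$ and all large $n$.

\section{Example of a many-body confinement: the triangular part}\label{s:law}

The Schur map $(U,z,T)\mapsto U(Z+T)U^*$, with $U$ taken modulo diagonal unitaries, is almost everywhere $n!$-to-one. There is one preimage for each ordering of the eigenvalues, and the Jacobian is a constant times $|\Delta(z)|^2$ \cite[Section 6.3]{HKPV}. This gives the following classical statement.

\begin{proposition}[Invariant ensembles]\label{p:schur}
Let $f\ge0$ be integrable on $M_n$ and invariant under unitary conjugation. Then $A_f(z)=\int f(Z+T)\db T$ is symmetric almost everywhere. Under $f\,\db X$ the eigenvalues, in uniformly random order, have distribution
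\[
\mathcal Z_n^{-1}|\Delta(z)|^2A_f(z)\,dz,\qquad \mathcal Z_n=\pi^nn^{-n(n+1)/2}\prod_{j=1}^nj!.
\]
Given the eigenvalues, listed in any order, $X$ is conjugate to $Z+T$, where $T$ has density proportional to $f(Z+T)$.
\end{proposition}

In particular, under $\Prob_n^V$ the eigenvalues follow the normalized measure \eqref{e:gibbs} with $\Phi_n=\Phi_n^V$.

For bi-invariant matrices we use the coordinates $z_j=e^{x_j/2+i\theta_j}$, and $d\theta$ is the uniform probability on the torus. Put $\rho=(n-1,\dots,1,0)$ and
\[
H(\ell)=\prod_{i<j}\frac{e^{\ell_i}-e^{\ell_j}}{\ell_i-\ell_j},\qquad
\gamma_\ell(dz)=|\Delta(z)|^2\,\D_\ell(dx)\,d\theta .
\]

\begin{proposition}[Bi-invariant ensembles]\label{p:bi}
Let $X=U\diag(e^{\ell/2})U'$.
\begin{enumerate}
\item[(a)] $\D_\ell$ is symmetric and log-concave. It is supported in the convex hull of the permutations of $\ell$.
\item[(b)] Let $R$ be the triangular factor in the QR decomposition of $X$. The vector $(\log R_{jj}^2)_j$ has law $Q_\ell=H(\ell)^{-1}e^{\rho\cdot x}\D_\ell$.
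\item[(c)] The eigenvalues of $X$, in uniformly random order, have law $\gamma_\ell/(n!H(\ell))$.
\end{enumerate}
\end{proposition}

\begin{proof}
By continuity we may take the $\ell_i$ distinct. By \cite{Ba}, the eigenvalues of the leading minors of $U\diag(\ell)U^*$ are uniformly distributed on the Gelfand--Tsetlin polytope with top row $\ell$. Its volume is $|\Delta(\ell)|/\prod_{j<n}j!$. The diagonal entries are the differences of consecutive row sums, so $\D_\ell$ is log-concave. Symmetry is clear, and the claim on the support is Schur's theorem.

Apply the same result to $X^*X$. The logarithm maps the polytope with top row $e^\ell$ onto the one with top row $\ell$. After this map, row $k$ sums to $\log\det(X^*X)_k=x_1+\dots+x_k$, where $x_j=\log R_{jj}^2$ and $(\cdot)_k$ denotes the leading $k\times k$ block. The inverse map has Jacobian $\exp\sum_{k<n}(x_1+\dots+x_k)=e^{\rho\cdot x}$. This proves (b).

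For (c), first let $X$ have a bi-invariant density $f$, so that $A_f$ depends only on $x$. The QR decomposition has Jacobian proportional to $\prod_jR_{jj}^{2(n-j)+1}$. Hence the law $Q$ of $(\log R_{jj}^2)_j$ is proportional to $e^{\rho\cdot x+\sum x_j}A_f\,dx$. Since $dz=\pi^ne^{\sum x_j}dx\,d\theta$, Proposition \ref{p:schur} shows that the eigenvalue law is proportional to $|\Delta(z)|^2e^{-\rho\cdot x}Q(dx)d\theta$. The constant is $1/n!$, because $e^{-\rho\cdot x}Q$ is symmetric and $\int|\Delta|^2d\theta$ is the sum of $e^{\rho'\cdot x}$ over the permutations $\rho'$ of $\rho$. Now let $f$ concentrate on the given singular values and use (b).
\end{proof}

\section{Proof of the general theorem}\label{s:proof}

\subsection{Idea of the proof}

For a measure $\gamma$ and a probability measure $\tau$, put $\Ent(\tau|\gamma)=\int\log\frac{d\tau}{d\gamma}d\tau$. The Gibbs variational formula \cite{DE} says that, if $0<\gamma(A)<\infty$, then
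\begin{equation}\label{e:var}
-\log\gamma(A)=\min_{\tau(A)=1}\Ent(\tau|\gamma).
\end{equation}
As in \cite{GZe}, we obtain every lower bound by choosing a trial law $\tau$. At speed $n^2$ we can afford to confine each of $n$ variables to a small set and to add independent noise to it. The noise averages out the logarithmic singularity.

To conclude we use the standard local criterion \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}. Let $\Gamma_n$ be exponentially tight measures on $\cP(\C)$ with $\log\Gamma_n(\cP(\C))=O(n^2)$. Suppose that, for every $\mu$,
\begin{equation}\label{e:loc}
\inf_{O\ni\mu}\limsup_n\frac1{n^2}\log\Gamma_n(O)\le-F(\mu)\le\inf_{O\ni\mu}\liminf_n\frac1{n^2}\log\Gamma_n(O),
\end{equation}
where $O$ runs over open sets. Then $F$ has compact level sets, and the large deviation bounds hold for $\Gamma_n$ with the function $F$. Applied to the whole space, they give the limit of the total mass, and hence the LDP for the normalized measures.

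\subsection{Proof of Theorem \ref{t:gen}}

Put $\mathcal W_n=\Phi_n-n^{-2}\sum_{i\ne j}\log|z_i-z_j|$, so that $d\gamma_n=e^{-n^2\mathcal W_n}dz$. By (S) we have $\mathcal W_n\ge\frac c2\|z\|_2^2-C'$. Hence $\gamma_n(\|z\|_2^2>L)\le e^{-n^2(cL/4-C'')}$, which gives exponential tightness and bounds the total mass from above.

\medskip\noindent\textbf{Upper bound.}
The set $\{\|z\|_2^2\le L\}$ has volume $e^{O(n)}$. So it is enough to show that $\liminf\mathcal W_n(z^n)\ge F(\mu)$ along any subsequence on which $\|z^n\|_2$ is bounded and $i_n(z^n)\to\mu$.

The kernel $\log|z-w|$ is upper semicontinuous, and its positive part is uniformly integrable. Truncating it from below gives $\limsup n^{-2}\sum_{i\neq j}\log|z_i^n-z_j^n|\le\Sigma(\mu)$.

Next suppose that $\Phi_n(z^n)\to L'<\infty$. Take $w^n$ from (A2), and let $\nu_\eps\in\cP_c$ be a limit point of $i_n(w^n)$. By (A1), $\Phi(\nu_\eps)\le L'+\eps$. Since $\nu_\eps\to\mu$ as $\eps\to0$, we get $\bar\Phi(\mu)\le L'$.

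\medskip\noindent\textbf{Lower bound.}
Let $F(\mu)<\infty$ and let $O\ni\mu$ be open. Choose $\nu_k\in\cP_c$ with $\nu_k\to\mu$ and $\Phi(\nu_k)\to\bar\Phi(\mu)$. By (S) their second moments are bounded. For fixed $k$, choose a bounded sequence $\zeta^n\in\C^n$ with $i_n(\zeta^n)\to\nu_k$.

Let $\tau$ be the law of $(1-t)\zeta^n+tw$, where the $w_i$ are independent and uniform in the unit disc. If $t$ is small, $k$ is large and then $n$ is large, $\tau$ is supported in $\{i_n\in O\}$. The function
\[
k_t(u)=\E\log|(1-t)u+t(w_1-w_2)|
\]
is continuous and has logarithmic growth. By subharmonicity, $k_t(u)\ge\log|(1-t)u|$. Since $\Ent(\tau|dz)=O(n)$, formula \eqref{e:var} and (A3) give
\[
\liminf_n\frac1{n^2}\log\gamma_n(i_n\in O)\ge-\Phi(\nu_k)-Ct(1+|\Phi(\nu_k)|)+\iint k_t(z-w)\,d\nu_k\,d\nu_k .
\]
As $k\to\infty$, the last integral tends to $\iint k_t\,d\mu\,d\mu\ge\Sigma(\mu)+\log(1-t)$. Letting $t\to0$ proves \eqref{e:loc}. Finally, $F$ is finite at the uniform law on the unit disc, so the total mass is at least $e^{-O(n^2)}$. \qed

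\section{Applications}\label{s:app}

Here we prove the three large deviation principles. The claims about zeros are proved in Section \ref{s:min}.

\subsection{Prescribed singular values}

The measure $\D_\ell$ is not a product. We build a trial law for it by tilting it and then contracting towards the mean.

\begin{lemma}[Lower bound for the diagonal]\label{l:diag}
Let $\sup_n\|\ell^n\|_1<\infty$, $q\in\cY_m$ and $J<\infty$. Suppose that
\[
\limsup_n\{\langle y,q\rangle-\Lambda_n(y,\ell^n)\}\le J\qquad\text{for all }y\in\cY_m .
\]
Then, for every $\eta>0$,
\[
\liminf_n\frac1{n^2}\log\D_{\ell^n}\big(\max_i|x_i-q(i/n)|\le\eta\big)\ge-J .
\]
\end{lemma}

\begin{proof}
Write $\langle y,q\rangle_n=\frac1n\sum_iy(i/n)q(i/n)$ and $\Lambda_n(y)=\Lambda_n(y,\ell^n)$. Fix $\kappa>0$, and let $y_n$ maximize $\langle y,q\rangle_n-\Lambda_n(y)-\frac\kappa2\langle y,y\rangle_n$ over $\cY_m$.

The functions $\Lambda_n$ vanish at $0$ and are uniformly Lipschitz on the finite-dimensional space $\cY_m$. So $y_n$ is bounded, and $\limsup\{\langle y_n,q\rangle_n-\Lambda_n(y_n)\}\le J$. The maximum is nonnegative, which gives $\limsup\kappa\langle y_n,y_n\rangle_n\le2J$. If $\kappa$ is small, it follows that $\|\kappa y_n\|_\infty\le\eta/2$ for large $n$.

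Let $\tau'$ be $\D_{\ell^n}$ tilted by $\exp(n\sum y_n(i/n)x_i)$. By symmetry its mean $\bar x$ is constant on each of the $m$ blocks of indices. The first order condition for $y_n$ reads $\bar x_i=q(i/n)-\kappa y_n(i/n)$. Therefore
\[
n^{-2}\Ent(\tau'|\D_{\ell^n})=\langle y_n,q-\kappa y_n\rangle_n-\Lambda_n(y_n)\le J+o(1).
\]
Let $x$ have law $\tau'$, and let $\tau$ be the law of $\bar x+n^{-2}(x-\bar x)$. Since $\|\ell^n\|_\infty=O(n)$, the law $\tau$ is supported in the required event for large $n$.

On its affine hull, $\D_{\ell^n}$ has a density $e^{-\psi}$ with $\psi$ convex. By Jensen's inequality $\psi(\bar x)\le\E\psi(x)$, and so $\E\psi(\bar x+n^{-2}(x-\bar x))\le\E\psi(x)$. The contraction lowers the differential entropy by at most $2n\log n$. Thus $\Ent(\tau|\D_{\ell^n})\le\Ent(\tau'|\D_{\ell^n})+2n\log n$, and \eqref{e:var} concludes the proof.
\end{proof}

To handle the angles, write
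\begin{equation}\label{e:split}
\log|z-z'|=\tfrac12\max(x,x')-g(x-x',\theta-\theta'),\qquad g(s,\phi)=-\log|1-e^{-|s|/2+i\phi}| .
\end{equation}

\begin{lemma}[Angular energy]\label{l:ang}
Let $\mu(\{0\})=0$, and put $w_j(\mu)=\iint e^{-j|x-x'|/2}\cos j(\theta-\theta')\,d\mu\,d\mu$. Then $w_j(\mu)\ge0$ and
\[
\iint g\,d\mu\,d\mu=\sum_{j\ge1}\frac{w_j(\mu)}j .
\]
This quantity vanishes only if $\mu$ is rotation invariant.
\end{lemma}

\begin{proof}
The function $e^{-j|s|/2}$ has a strictly positive Fourier transform. So $w_j\ge0$, with equality only if the $x$-marginal of $e^{ij\theta}\mu$ vanishes. For $r<1$ and $|u|\le1$ we have $-\log|1-ru|=\sum_j r^j\re(u^j)/j$ and $|1-ru|^2\ge r|1-u|^2$. Take $u=e^{-|x-x'|/2+i(\theta-\theta')}$, integrate, and let $r\to1$. The last inequality gives one bound, and Fatou's lemma gives the other.
\end{proof}

\begin{proof}[Proof of the LDP in Theorem \ref{t:ring}]
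The function $\log\frac{e^s-e^t}{s-t}$ is continuous and lies between $s$ and $t$. So $n^{-2}\log(n!H(\ell^n))$ tends to the last term of $I_\sigma$. By Proposition \ref{p:bi}(c), it remains to prove \eqref{e:loc} for the image of $\gamma_{\ell^n}$ under $i_n$, with $F=J_\sigma-\Sigma$.

By Proposition \ref{p:bi}(a), $\|(|x|-K)^+\|_1\le\|(|\ell^n|-K)^+\|_1$. This tends to $0$ as $K\to\infty$, uniformly in $n$. So $i_n(z)$ stays in a compact set $\mathcal K$ on which $\log|z|$ is uniformly integrable. On $\mathcal K$, the map $\mu\mapsto q_\mu$ is continuous into $L^1$.

\medskip\noindent\textbf{Upper bound.}
We may assume that $\mu\in\mathcal K$. Let $y\in\cY$, $\eta>0$ and $b>\Sigma(\mu)$. If $O$ is small and $n$ is large, then on $\{i_n\in O\}$ we have
\[
|\Delta(z)|^2\le e^{bn^2},\qquad \frac1n\sum_iy(i/n)x_i^\downarrow\ge\langle y,q_\mu\rangle-\eta,
\]
where $x^\downarrow$ is the decreasing rearrangement of $x$. The symmetry of $\D_{\ell^n}$ and Chebyshev's inequality give
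\[
\gamma_{\ell^n}(i_n\in O)\le n!\exp\big(n^2(b+\eta-\langle y,q_\mu\rangle+\Lambda_n(y,\ell^n))\big).
\]
Optimizing over $y$, $\eta$ and $b$ proves the first inequality in \eqref{e:loc}.

\medskip\noindent\textbf{Lower bound.}
Let $F(\mu)<\infty$ and $O\ni\mu$. Sorting an independent sample of $\mu$ by modulus, we find points $e^{\xi_i/2+i\phi_i}$, $i\le n$, with two properties. Their empirical measure tends to $\mu$, and the step function with values $\xi_i$ tends to $q_\mu$ in $L^1$.

Let $q^m$ be the conditional expectation of $q_\mu$ onto $\cY_m$, and let $B_n=\{\max_i|x_i-q^m(i/n)|\le\eta\}$. Since $\langle y,q^m\rangle=\langle y,q_\mu\rangle$ for $y\in\cY_m$, Lemma \ref{l:diag} gives
\[
\D_{\ell^n}(B_n)\ge e^{-n^2(J_\sigma(\mu)+o(1))}.
\]
On $B_n$ we have $\|x-\xi\|_1\le\|q^m-q_\mu\|_1+\eta+o(1)$.

Given $x\in B_n$, take as trial angles $\theta_i=\phi_i+u_i$, where the $u_i$ are independent and uniform on $[-\delta,\delta]$. The resulting configurations lie in $\{i_n\in O\}$ if $\delta$, $\eta$ and $1/m$ are small and $n$ is large. Averaging over the noise replaces $g$ by
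\[
g_\delta(s,\phi)=\sum_{j\ge1}\frac1j\Big(\frac{\sin j\delta}{j\delta}\Big)^2e^{-j|s|/2}\cos j\phi ,
\]
which is bounded and uniformly continuous. By \eqref{e:var} and \eqref{e:split},
\[
\frac1{n^2}\log\int\mathbf 1_{\{i_n\in O\}}|\Delta|^2d\theta\ge\frac1{n^2}\sum_{i\ne j}\Big(\tfrac12\max(x_i,x_j)-g_\delta(x_i-x_j,\phi_i-\phi_j)\Big)-o(1).
\]
Keep $\delta$ fixed, and let $n\to\infty$, then $m\to\infty$ and $\eta\to0$. Uniformly on $B_n$, the right side approaches $\iint(\frac12\max(x,x')-g_\delta)\,d\mu\,d\mu$. By Lemma \ref{l:ang} this is at least $\Sigma(\mu)$. Integrating over $B_n$ finishes the proof.
\end{proof}

\subsection{The Feinberg--Zee model}

In this subsection $V=v(X^*X)$, $p=2\deg v$ and $\Phi_n=\Phi_n^V$. Multiplying $Z+T$ by a diagonal unitary matrix shows that $\Phi_n$ depends only on the moduli $|z_i|$.

\begin{lemma}[Stability, truncation and smoothing]\label{l:fzest}
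We have $c\|z\|_p^p-C\le\Phi_n(z)\le C(1+\|z\|_p^p)$ and
\begin{equation}\label{e:fzlip}
|\Phi_n(z)-\Phi_n(z')|\le C(1+\|z\|_p+\|z'\|_p)^{p-1}\|z-z'\|_p .
\end{equation}
Moreover, (S), (A2) and (A3) hold.
\end{lemma}

\begin{proof}
We have $c\|X\|_p^p-C\le\tr V(X)\le C(1+\|X\|_p^p)$. By H\"older's inequality, $\tr V$ satisfies the analogue of \eqref{e:fzlip}. The lower bound on $\Phi_n$ follows from $\|Z+T\|_p\ge\max(\|z\|_p,\|T\|_2)$. By \eqref{e:var},
\begin{equation}\label{e:varT}
\Phi_n(z)=\min_\tau\big\{\E_\tau\tr V(Z+T)+n^{-2}\Ent(\tau|\db T)\big\},
\end{equation}
and the minimum is attained at $\nu_z$. A Gaussian trial law gives the upper bound.

Using $\nu_z$ as a trial law for the potential $V/2$ gives $\frac12\E_{\nu_z}\tr V\le\Phi_n(z)-\Phi_n^{V/2}(z)$. Hence $\E_{\nu_z}\|Z+T\|_p^p\le C(1+\|z\|_p^p)$. Using $\nu_z$ as a trial law for $z'$ then gives \eqref{e:fzlip}. Assumptions (S) and (A3) follow.

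For (A2), let $\Phi_n(z)\le L$. Define $w$ by setting the $\lfloor\eps n\rfloor$ coordinates of largest modulus to zero, so that $\|w\|_\infty\le C_L\eps^{-1/p}$. Let $P$ be the projection onto the other coordinates. Put $T'=PTP$, $T''=T-T'$, $X=Z+T$ and $X'=PXP=\diag(w)+T'$.

For small $c>0$, the function $v(a)-ca$ on $[0,\infty)$ is the sum of a nondecreasing function and a function of bounded variation. The singular values of $X'$ are at most those of $X$, and $X-X'$ has rank at most $2\eps n$. Hence
\[
\tr V(X)\ge\tr V(X')+c\|T''\|_2^2-C\eps .
\]
The matrix $T''$ has at most $2\eps n^2$ entries. Integrating them out gives $\Phi_n(z)\ge\Phi^\circ-C\eps$, where $\Phi^\circ=-n^{-2}\log\int e^{-n^2\tr V(X')}\db T'$.

Now use \eqref{e:varT} at $w$. Let $T'$ follow the Gibbs law of this last integral, and let $T''$ be independent with law $e^{-n^2\|T''\|_2^2}\db T''$. As above, $\E\|X'\|_p^p\le C_L$. Also $\E\|T''\|_p^p\le C\eps$, because $T''$ has rank at most $2\eps n$ and $\E\|T''\|^p\le C$. So $\Phi_n(w)\le\Phi^\circ+C_L\eps^{1/p}$, which proves (A2).
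\end{proof}

In this model, a singular value of size $e^{-\delta n}$ has no cost at speed $n^2$, but it changes the determinant. This is why $J^+$ appears instead of $J$.

\begin{lemma}[One small singular value]\label{l:out}
Suppose that $(\ell^n_1,\dots,\ell^n_{n-1})$ is uniformly bounded, with empirical measure tending to $\sigma$. Suppose that $\ell_n^n=-\delta n+O(1)$ with $\delta\ge0$. Then $\liminf\Lambda_n(y,\ell^n)\ge\Lambda(y,\sigma)-\delta\min y$ for all $y\in\cY$.
\end{lemma}

\begin{proof}
Let $Y=\diag(y(i/n))$ and $u=Ue_n$. Let $\ell'$ be $\ell^n$ with its last entry set to zero. Then
\[
\Tr(YU\diag(\ell^n)U^*)=\Tr(YU\diag(\ell')U^*)+\ell_n^n\,u^*Yu .
\]
Any two unit vectors are related by a unitary matrix that differs from the identity by a matrix of rank at most two. Multiplying $U$ on the left by such a matrix changes the first term on the right by $O(1)$. So conditioning on $u$ changes $\E\exp(n\Tr(YU\diag(\ell')U^*))$ by a factor $e^{O(n)}$, and
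\[
e^{n^2\Lambda_n(y,\ell^n)}=e^{n^2\Lambda_n(y,\ell')+O(n)}\,\E e^{n\ell_n^nu^*Yu}.
\]
With probability at least $e^{-O(n\log n)}$, the vector $u$ is within $1/n$ of a basis vector on which $Y$ is minimal. On this event $u^*Yu=\min y+O(n^{-2})$.
\end{proof}

\begin{proof}[Proof of (A1) and \eqref{e:fz}]
Under $e^{-n^2\tr V}\db X$, the eigenvalues $a_i=e^{\ell_i}$ of $X^*X$ have distribution $\Delta(a)^2e^{-n\sum v(a_i)}da/\mathcal Z_n'$, where $\mathcal Z_n'=n^{-n^2}\prod_{j\le n}j!(j-1)!$. Comparing Propositions \ref{p:schur} and \ref{p:bi}(c) gives
\begin{equation}\label{e:mix}
e^{-n^2\Phi_n+\sum x_j}\,dx=\kappa_n\int M_n(d\ell)\,\D_\ell(dx),\qquad
M_n(d\ell)=|\Delta(a)\Delta(\ell)|\,e^{-n\sum v(a_i)}da .
\end{equation}
Here $\kappa_n=\mathcal Z_n/(\pi^nn!\mathcal Z_n')$, and Stirling's formula gives $n^{-2}\log\kappa_n\to\frac34$.

By \eqref{e:fzlip}, it suffices to prove (A1) for $\nu$ with $q=q_\nu$ bounded, along one sequence with the right moduli. We take $\bar x_i=q(\frac{i-1/2}n)$ and view $\Phi_n$ as a function of $x$. For bounded $x'$, let
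\[
\Psi_n(x',\eta)=-\frac1{n^2}\log\int M_n(d\ell)\,\D_\ell(\|x-x'\|_\infty\le\eta).
\]
By \eqref{e:mix} and \eqref{e:fzlip},
\begin{equation}\label{e:psi}
\Phi_n(x')=\Psi_n(x',\eta)-\tfrac34+O(\eta)+o(1).
\end{equation}
Let $\Psi$ be the infimum in \eqref{e:fz}.

\medskip\noindent\textbf{Lower bound on $\Phi_n$.}
Only those $\ell$ with $\sum\ell_i=\sum x_i\ge-Cn$ contribute to $\Psi_n(\bar x,\eta)$. For them, both $\|\ell\|_1$ and $n^{-2}\log|\Delta(a)\Delta(\ell)|$ are at most $C+\frac Cn\sum\log(1+a_i)$. Since $v(a)\ge ca-C$, the region $\|a\|_1>L$ contributes at most $e^{-n^2(cL/4-C)}$.

The remaining region has volume $e^{O(n)}$ for $da$. On it, $i_n(\ell)$ stays in the weakly compact set $\{\int(|s|+e^s)d\sigma\le L'\}$. Suppose that $i_n(\ell^n)\to\sigma$ in this set. As in the proof of Theorem \ref{t:gen}, $n^{-2}\log(dM_n/da)$ has upper limit at most $-\mathcal E(\sigma)$.

For $y\ge0$, the function $\Lambda_n(y,\ell)$ is nondecreasing in each $\ell_i$. The empirical measure of $\max(\ell^n,-K)$ converges in $W_1$. Letting $K\to\infty$, we get $\limsup\Lambda_n(y,\ell^n)\le\Lambda(y,\sigma)$. By Chebyshev's inequality,
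\[
\limsup_n\frac1{n^2}\log\D_{\ell^n}(\|x-\bar x\|_\infty\le\eta)\le-\langle y,q\rangle+\Lambda(y,\sigma)+\eta\|y\|_\infty .
\]
Cover the compact set by finitely many small neighbourhoods, each with its own $y$. Then let $\eta\to0$, and finally $L\to\infty$. With \eqref{e:psi}, this gives $\liminf\Phi_n(\bar x)\ge\Psi-\frac34$.

\medskip\noindent\textbf{Upper bound on $\Phi_n$.}
Fix $\sigma$ with $\mathcal E(\sigma)+J_\sigma^+(\nu)<\infty$, an integer $m$, and $\eta>0$. Condition $\sigma$ on a large interval and convolve it with a narrow uniform law. This gives $\sigma'$ with compact support and bounded density such that
\[
W_1(\sigma,\sigma')\le\eta/m,\qquad \mathcal E(\sigma')\le\mathcal E(\sigma)+\eta .
\]
For the second inequality, use dominated convergence for the conditioning. For the convolution, $\mathcal E$ is the convex translation invariant functional $-\iint\log|s-t|$ plus terms with continuous kernels.

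Put $q'=q^m-\eta$, where $q^m$ is the conditional expectation of $q$ onto $\cY_m$. For $y\in\cY_m$ with $y\ge0$ we have $\int y\ge\|y\|_\infty/m$. So \eqref{e:lip} gives
\[
\langle y,q'\rangle-\Lambda(y,\sigma')\le J_\sigma^+(\nu).
\]
Taking $y$ constant and large shows that $\delta=\int s\,d\sigma'-\int q'$ is nonnegative. The expression $\langle y,q'\rangle-\Lambda(y,\sigma')+\delta\min y$ does not change when a constant is added to $y$. It is therefore at most $J^+_\sigma(\nu)$ for every $y\in\cY_m$.

We now choose a product trial law $\tau$ for $\ell$. Cut $\sigma'$ into $n-1$ consecutive pieces of equal mass. For $i<n$, let $\ell_i$ follow the normalized $i$-th piece. Let $\ell_n$ be uniform on a unit interval located at $-\delta n+O(1)$, at distance at least one to the left of the support of $\sigma'$.

The density of $\tau$ is at most $(Cn)^n$. The kernel $-\log(|e^s-e^t||s-t|)$ is bounded below on the support of $\sigma'$, and bounded above on the pairs that involve $\ell_n$. Hence
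\[
\Ent(\tau|M_n)\le n^2\mathcal E(\sigma')+O(n\log n).
\]
Lemmas \ref{l:out} and \ref{l:diag} apply to every sequence $\ell^n$ taken in the supports of these trial laws. With $x'_i=q'(i/n)$, they give
\[
\D_\ell(\|x-x'\|_\infty\le\eta)\ge e^{-n^2(J_\sigma^+(\nu)+o(1))}
\]
uniformly on the support of $\tau$. By \eqref{e:var}, $\limsup\Psi_n(x',\eta)\le\mathcal E(\sigma)+J^+_\sigma(\nu)+\eta$. Apply \eqref{e:psi} and \eqref{e:fzlip}, and let $m\to\infty$ and $\eta\to0$. This gives $\limsup\Phi_n(\bar x)\le\Psi-\frac34$.
\end{proof}

The LDP in Theorem \ref{t:fz} now follows from Proposition \ref{p:schur} and Theorem \ref{t:gen}.

\subsection{Convex potentials}

Let $V$ be as in Theorem \ref{t:cvx}, with $c\le1$, and write $\Phi_n=\Phi^V_n$. The gradient $\nabla V$ of $\tr V$ for the inner product $\re\tr(X^*Y)$ is a polynomial. It satisfies
\begin{equation}\label{e:mono}
\re\tr\big((\nabla V(X)-\nabla V(Y))^*(X-Y)\big)\ge2c\|X-Y\|_2^2 .
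\end{equation}
We use two concentration inequalities \cite[Section 2.3]{Le}. Let a probability measure on a Euclidean space have density $e^{-\psi}$ with $\mathrm{Hess}\,\psi\ge\kappa$. Then a $1$-Lipschitz function exceeds its mean by $r$ with probability at most $e^{-\kappa r^2/2}$. Also, the distance to a set of measure at least $\frac12$ exceeds $r$ with probability at most $2e^{-\kappa r^2/4}$.

For $m\ge1$, let $p_1,\dots,p_m$ be the coordinate projections onto the blocks $\{i:\frac{a-1}m<\frac in\le\frac am\}$.

\begin{lemma}[The diagonal blocks are small]\label{l:blocks}
Under $\nu_z$, the moments of $\|T\|$ are bounded uniformly in $n$ and $z$. There is $M$, depending only on $c$, such that for every $m$ the event
\begin{equation}\label{e:good}
\|T\|\le M,\qquad\max_a\|p_aTp_a\|\le M/\sqrt m
\end{equation}
has $\nu_z$-probability tending to one exponentially fast in $n$, uniformly in $z$.
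\end{lemma}

\begin{proof}
The measure $\nu_z$ is invariant under conjugation by diagonal unitaries, so $\E T=0$. For unit vectors $u,u'$, concentration gives $\nu_z(\re u^*Tu'>r)\le e^{-cnr^2}$. Let $P$ be a projection of rank $k$. A $\frac14$-net of the unit sphere of its range gives $\nu_z(\|PTP\|>2r)\le9^{4k}e^{-cnr^2}$. Apply this with $P=1$ and $P=p_a$.
\end{proof}

\begin{proposition}[Convergence of moments]\label{p:mom}
Let $\zeta:(0,1]\to\C$ be a step function and $z_i=\zeta(i/n)$. For every polynomial $P$ in $X,X^*$, the variable $\tr P(Z+T)$ under $\nu_z$ converges in $L^1$ to a constant. The same holds for $\tr P(X)$ under $\Prob_n^V$, and there is $R$ with $\Prob^V_n(\|X\|\le R)\to1$.
\end{proposition}

\begin{proof}
Let $G_t$ be a matrix Brownian motion with independent complex entries of variance $t/n$. Let $\Pi$ be the orthogonal projection onto $\mathcal T_n$. Then $\nu_z$ is the stationary law of
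\[
dT_t=-\Pi\nabla V(Z+T_t)\,dt+2\Pi\,dG_t ,
\]
and we take $T_t$ stationary. We compare $T_t$ with a recursion that involves finitely many blocks.

Put $\Pi_mT=\sum_{a<b}p_aTp_b$. Let $K$ be the set of $S$ in the range of $\Pi_m$ with $\|p_aSp_b\|\le M$ for all $a<b$. The nearest point projection $\chi$ onto the convex set $K$ truncates the singular values of each block at $M$, and it is $1$-Lipschitz for $\|\cdot\|_2$. For $\delta>0$ put
\[
h(S)=S-\delta\Pi_m\nabla V(Z+S),\qquad N_k=2\Pi_m(G_{(k+1)\delta}-G_{k\delta}),
\]
and define $Y_0=0$ and $Y_{k+1}=\chi(h(Y_k)+N_k)$.

On $K$, the map $S\mapsto\nabla V(Z+S)$ is Lipschitz for $\|\cdot\|_2$, with a constant $L_m$ independent of $n$. If $\delta L_m^2\le2c$ and $c\delta<1$, then \eqref{e:mono} shows that $h$ is $(1-c\delta)$-Lipschitz on $K$.

Write $|||\cdot|||=(\E\|\cdot\|_2^2)^{1/2}$ and $S_k=\chi(\Pi_mT_{k\delta})$. When $T_{k\delta}$ satisfies \eqref{e:good}, we have $S_k=\Pi_mT_{k\delta}$, $\|S_k\|\le2M$ and $\|S_k-T_{k\delta}\|\le M/\sqrt m$. The equation for $T_t$ gives $S_{k+1}=\chi(h(S_k)+N_k+E_k)$, where
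\[
E_k=\Pi_mT_{k\delta}-S_k-\int_{k\delta}^{(k+1)\delta}\Pi_m\big[\nabla V(Z+T_t)-\nabla V(Z+S_k)\big]dt .
\]
For $t$ in this interval, $\E\|T_t-T_{k\delta}\|_2^4\le C\delta^2$. Lemma \ref{l:blocks} and H\"older's inequality then give
\[
\limsup_n|||E_k|||\le C\delta(m^{-1/2}+\delta^{1/2}),
\]
with $C$ independent of $m$, $\delta$ and $k$. Since $|||S_{k+1}-Y_{k+1}|||\le(1-c\delta)|||S_k-Y_k|||+|||E_k|||$, we obtain
\[
\limsup_n|||T_{k\delta}-Y_k|||\le C\big(m^{-1/2}+\delta^{1/2}+(1-c\delta)^k\big).
\]
This is less than any given $\eps$ if we choose $m$, then $\delta$, then $k$.

Let $Y$ be $Y_k$ with its singular values truncated at $M$. Since $\|T_{k\delta}\|\le M$ with overwhelming probability, $\limsup|||T_{k\delta}-Y|||\le\eps$ as well. Hence
\[
\limsup_n\E|\tr P(Z+T_{k\delta})-\tr P(Z+Y)|\le C_P\,\eps .
\]
The matrix $Y$ is built from $Z$, the $p_a$ and $k$ independent Ginibre matrices, by finitely many polynomial operations and applications of continuous functional calculus. The Ginibre matrices have bounded norms with probability tending to one. By Voiculescu's asymptotic freeness theorem \cite[Section 5.4]{AGZ} and polynomial approximation, the bounded variable $\tr P(Z+Y)$ converges in probability to a constant. As $\eps$ is arbitrary, the first claim follows.

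Under $\Prob_n^V$, integration by parts gives $\E\re\tr(X^*\nabla V(X))=2$. With \eqref{e:mono} this bounds $\E\|X\|_2^2$. So $\E X$, which is a multiple of the identity, is bounded. The proof of Lemma \ref{l:blocks} bounds $\|X-\E X\|$. Now repeat the argument with $Z=0$, with $\Pi$ and $\Pi_m$ replaced by the identity, and with $K$ a large ball for the operator norm.
\end{proof}

\begin{proof}[Proof of the LDP in Theorem \ref{t:cvx}]
We check the assumptions of Theorem \ref{t:gen}. Assumption (S) follows from $\tr V(X)\ge\frac c2\|X\|_2^2-C$.

The potentials $V_s=sV+(1-s)X^*X$, $s\in[0,1]$, satisfy the same convexity hypothesis, and $\Phi_n^{V_0}(z)=\|z\|_2^2$. Differentiating in $s$, we find
\[
\Phi_n(z)=\|z\|_2^2+\int_0^1\E_s\big[\tr V(Z+T)-\|Z+T\|_2^2\big]\,ds,
\]
where $\E_s$ refers to the measure $\nu_z$ associated with $V_s$. By Lemma \ref{l:blocks}, $\Phi_n$ is bounded on $\{\|z\|_\infty\le R\}$, uniformly in $n$. By Proposition \ref{p:mom} and dominated convergence, $\Phi_n$ converges along vectors given by a step function.

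The gradient of $\Phi_n$ is the diagonal of $\E\nabla V(Z+T)$. So $|\Phi_n(z)-\Phi_n(z')|\le C_R\|z-z'\|_1$ on $\{\|z\|_\infty\le R\}$. Up to permutations, every sequence in (A1) is approximated in $\|\cdot\|_1$ by vectors given by a step function. This proves (A1).

By Pr\'ekopa's theorem, $\Phi_n$ is convex. Convexity and the bound on $\{\|w\|_\infty\le1\}$ give (A3). For (A2), replace the $\lfloor\eps n\rfloor$ coordinates of largest modulus by their average. By (S), the new vector is bounded by $C_L\eps^{-1/2}$. It is an average of permutations of $z$, so $\Phi_n$ does not increase.
\end{proof}

\section{The zeros of the rate functions}\label{s:min}

Each rate function has at least one zero. If $\mu$ is a zero, then the empirical eigenvalue measure lies in any given neighbourhood of $\mu$ with probability $e^{-o(n^2)}$. We show that this property determines $\mu$.

\subsection{The single ring law}

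Let $X$ be the matrix of Theorem \ref{t:ring}, or that of Theorem \ref{t:fz} with $\sigma=\sigma_v$. Let $e^{\ell_i}$ be the eigenvalues of $X^*X$. In both cases the following statements hold for large $n$, with some $c'>0$.
\begin{itemize}
\item For each neighbourhood $O$ of $\sigma$, we have $i_n(\ell)\in O$ with probability at least $1-e^{-c'n^2}$.
\item For each $\delta>0$ and all large $K$, we have $\|(\ell-K)^+\|_1\le\delta$ with probability at least $1-e^{-c'n^2}$.
\end{itemize}
For the Feinberg--Zee model, the first statement follows from the classical LDP for the log-gas $(e^{\ell_i})$ \cite[Chapter 5]{HP}, whose equilibrium measure has no atoms. The second follows from $\Prob(\|e^\ell\|_1>L)\le e^{-n^2}$, valid for large $L$.

\begin{lemma}[Concentration of the QR diagonal]\label{l:qr}
Let $x_j=\log R_{jj}^2$, $0<t'<t<1$ and $\delta>0$. There is $c'>0$ such that, for large $n$,
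\[
\Prob\Big(\Big|\frac1n\sum_{t'n<j\le tn}x_j-\int_{t'}^tr_\sigma\Big|>\delta\Big)\le e^{-c'n^2}.
\]
\end{lemma}

\begin{proof}
Put $A=X^*X$ and $k=\lfloor tn\rfloor$. Recall that $x_1+\dots+x_k=\log\det A_k$.

Suppose first that $\ell$ is deterministic, $\|\ell\|_\infty\le K$ and $i_n(\ell)\to\sigma$. Then $\log\det A_k$ is a $C_K\sqrt n$-Lipschitz function of the Haar matrix for the Hilbert--Schmidt norm. It deviates from its mean by $\delta n$ with probability at most $2e^{-c_K\delta^2n^2}$ \cite[Section 4.4]{AGZ}.

By asymptotic freeness, the spectral measure of $A_k$ tends to a free compression, whose $S$-transform is $u\mapsto\mathcal S(tu)$. A law with compact support in $(0,\infty)$ and $S$-transform $\mathcal S'$ has logarithmic mean $-\int_0^1\log\mathcal S'(-u)du$ \cite{HM}. Hence $\frac1n\E\log\det A_k\to\int_0^tr_\sigma$. This proves the lemma in the bounded case. Since the sequence $\ell$ was arbitrary, the bound is uniform for $i_n(\ell)$ in a small neighbourhood of $\sigma$.

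In general we truncate $\ell$ to $[-K,K]$ and keep the eigenvectors of $A$. The function $r$ of the truncated law tends to $r_\sigma$ locally uniformly as $K\to\infty$. Each $e^{x_j}$ is a Schur complement, so it is nondecreasing in $A$, and $\sum_jx_j=\sum_i\ell_i$. The truncation from above therefore changes any partial sum of the $x_j$ by at most $n\|(\ell-K)^+\|_1$.

For the truncation from below, let $A'=\max(A,e^{-K})$. Let $P$ be the spectral projection of $A$ on $[e^{-K},\infty)$, and let $n-b$ be its rank. Since $A\ge A'-e^{-K}(1-P)$ and $A'\ge e^{-K}$, we have
\[
\det P_k\le\det A_k/\det A'_k\le1 .
\]
Given $\ell$, the variable $\det P_k$ is a product of independent $\mathrm{Beta}(n-b-j+1,b)$ variables, $j\le k$. Suppose that $b\le\eta n$ with $\eta\le(1-t)/2$, and put $s=(1-t)n/4$. Each factor has moment of order $-s$ at most $2^b$. So
\[
\Prob(\det P_k\le e^{-\delta n}\mid\ell)\le2^{\eta n^2}e^{-\delta(1-t)n^2/4}.
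\]
Choose $\eta$ small. Then choose $K$ so large that $b\le\eta n$ outside an event of probability $e^{-c'n^2}$. The three estimates together prove the lemma.
\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{t:ring} and \ref{t:fz}]
Let $\mu$ be a zero of the rate function, so that $\Sigma(\mu)$ is finite and $\mu(\{0\})=0$. Let $\mu^\circ$ be its average over rotations. Then $J_\sigma(\mu^\circ)=J_\sigma(\mu)$ in the first model. In the second, $\bar\Phi(\mu^\circ)\le\bar\Phi(\mu)$, because $\Phi_n$ depends only on the moduli. By \eqref{e:split} and Lemma \ref{l:ang}, $\Sigma(\mu^\circ)>\Sigma(\mu)$ unless $\mu=\mu^\circ$. So $\mu$ is rotation invariant.

Integrating Proposition \ref{p:bi}(c) over the angles shows that, given $\ell$, the vector $(\log|z_j|^2)_j$ follows the symmetrization of $Q_\ell$. Among the permutations of a vector $x$, the density $e^{\rho\cdot x}$ is largest at the decreasing one. Hence every symmetric event $B$ satisfies
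\[
Q_\ell(B)\le n!\,Q_\ell(B\cap\{x_1\ge\dots\ge x_n\}).
\]
So, with probability $e^{-o(n^2)}$, the QR diagonal is nonincreasing and its empirical measure is as close as we wish to the law of $q_\mu$. On this event $\frac1n\sum_{t'n<j\le tn}x_j$ is close to $\int_{t'}^tq_\mu$. Lemma \ref{l:qr} forces $\int_{t'}^tq_\mu=\int_{t'}^tr_\sigma$ for all $0<t'<t<1$. Thus $\mu=\mu_\sigma$.
\end{proof}

\subsection{The Brown measure of a convex model}

Let $\xi$ be an element of a von Neumann algebra with a tracial state $\omega$. Its Brown measure is $\beta_\xi=\frac1{2\pi}\Delta_w\,\omega(\log|\xi-w|)$, where $\Delta_w$ is the Laplacian. It depends only on the $*$-moments of $\xi$, and it is supported in the spectrum. If $\xi$ is block upper triangular for projections $e_a$ with $\sum e_a=1$, then by \cite[Proposition 2.24]{HS}
\begin{equation}\label{e:brown}
\beta_\xi=\sum_a\omega(e_a)\,\beta_{e_a\xi e_a},
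\end{equation}
where each Brown measure on the right is computed in the corresponding corner.

\begin{proof}[End of the proof of Theorem \ref{t:cvx}]
By Proposition \ref{p:mom}, there are conjugation invariant sets $\mathcal A_n\subset\{\|X\|\le R\}$, of probability at least $\frac12$, on which the $*$-moments converge uniformly. Their limits are those of a bounded operator, whose Brown measure we call $\beta$. Concentration gives
\[
\Prob_n^V\big(\mathrm{dist}_2(X,\mathcal A_n)>\eta\big)\le2e^{-c\eta^2n^2/2}.
\]
Let $\mu$ be a zero of the rate function, and fix $m$. Divide the disc of radius $R+1$ into finitely many cells of diameter at most $m^{-1/2}$. List the eigenvalues cell by cell, with those outside the disc last. By Proposition \ref{p:schur} and Lemma \ref{l:blocks}, given the eigenvalues, the triangular part satisfies \eqref{e:good} with probability at least $\frac12$ for large $n$.

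Since $e^{-o(n^2)}$ is eventually larger than $4e^{-c\eta^2n^2/2}$, a diagonal argument yields matrices $X_n=Z_n+T_n$ with the following properties. The diagonal is ordered as above, $i_n(Z_n)\to\mu$, the matrix $T_n$ satisfies \eqref{e:good}, and $\|X_n-X_n'\|_2\to0$ for some $X_n'\in\mathcal A_n$.

The diagonal entries of $X_n'$ are bounded by $R$. So the entries of $Z_n$ outside the disc of radius $R+1$ number $o(n)$, and setting them to zero changes $Z_n$ by $o(1)$ in $\|\cdot\|_2$. We make this change. In a tracial ultraproduct of the algebras $M_n$, the sequences $X_n$ and $X_n'$ then define the same element $\xi$, and $\beta_\xi=\beta$.

Take the common refinement of the partition of the indices by cells and the partition by $p_1,\dots,p_m$. It defines finitely many projections $e_a$ in the ultraproduct, for which $\xi$ is block upper triangular. We discard those that are zero. For a point $w_a$ of the corresponding cell, \eqref{e:good} gives
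\[
\|e_a\xi e_a-w_ae_a\|\le(M+1)/\sqrt m .
\]
By \eqref{e:brown}, $\beta$ is within $W_1$-distance $(M+1)/\sqrt m$ of $\sum_a\omega(e_a)\delta_{w_a}$. The latter measure is within $1/\sqrt m$ of $\mu$. Letting $m\to\infty$ gives $\mu=\beta$.
\end{proof}

\end{document}
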